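\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\secref}[1]{\S\ref{#1}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\keywords{Landau Equation, Special Relativity, Coulomb Interaction, H-Theorem, Large Data.}
\subjclass[2020]{Primary 35Q20, 82C40, 83A05, 35D30.}

\title[Landau Equation without Renormalization]{Global Existence for the Ultra-Relativistic Landau Equation without Renormalization}
\author{Claude}
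\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Landau equation for massless particles with Coulomb interaction in a three-dimensional periodic box. We show that Boltzmann's entropy is one of infinitely many Lyapunov functionals: the integral of $F\,\Phi(\log F-p\cdot\nabla_p\log F)$ does not increase if $\Phi'>0$ and $0\le\Phi''\le\Phi'$. The endpoint $\Phi=\exp$ is sharp. It bounds the $L^2$ norm for all time, uniformly in the Knudsen number, with no smallness or symmetry assumption. We use it to construct global solutions for data of arbitrary size. Their collision terms are locally integrable, they solve the equation in the sense of distributions with neither renormalization nor a defect measure, and they approach the family of global J\"uttner equilibria. The proof lifts the collision operator to an Ornstein--Uhlenbeck operator on spinors and uses the sharp logarithmic Sobolev inequality.
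\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Belyaev and Budker \cite{BB} derived the kinetic equation for fast charged particles in 1956. With the speed of light and the coupling constant set to one, it reads
\begin{equation}\label{RL}
\partial_tF+\frac{p}{p^0}\cdot\nabla_xF=Q(F,F),\qquad F(0,x,p)=F_0(x,p).
\end{equation}
Here $t\ge0$, $x\in\T^3$, $p\in\R^3$, and $p^0=\sqrt{M^2+|p|^2}$ for particles of mass $M$. The collision operator is
\[
Q(F,F)=\nabla_p\cdot\int_{\R^3}\mathbb K(p,q)\big[F(q)\nabla_pF(p)-F(p)\nabla_qF(q)\big]dq,
\]
where, with $\varrho=p^0q^0-p\cdot q$,
\[
\mathbb K=\frac{\varrho^2\big[(\varrho^2-M^4)I-M^2(p\otimes p+q\otimes q)+\varrho\,(p\otimes q+q\otimes p)\big]}{p^0q^0(\varrho^2-M^4)^{3/2}}.
\]
This operator replaces the Boltzmann operator without angular cut-off when the interaction is Coulombian, so that grazing collisions dominate. We take $M=0$ throughout. This is the regime of a plasma whose temperature is far above the rest energy. Equations of this form also describe small-angle scattering in the early stage of heavy ion collisions \cite{Mu}.

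Jang and Strain \cite{JS}, motivated in part by such plasmas, solved the relativistic Boltzmann equation with long-range interactions near equilibrium. Far from equilibrium the theory of all these equations meets one obstacle. The only known global bounds come from the conservation laws and the entropy, and they place $F$ in $L\log L$. The collision operator is quadratic and local in $x$, so these bounds do not even define it as a distribution. This is why the large-data theory is formulated for renormalized solutions and, for long-range forces, allows an unknown defect measure on the right side.

We remove this obstacle for \eqref{RL} with $M=0$. The equation has further H-theorems, and one of them controls $\|F(t)\|_{L^2_{x,p}}$. This turns out to be enough to solve the equation itself. We know of no earlier global $L^2$ bound, and no earlier construction of distributional solutions, for large data without symmetry for a three-dimensional Landau or Boltzmann equation with local collisions and classical statistics.

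\subsection{A brief history of previous results on relativistic equations}
Near the J\"uttner equilibrium, global smooth solutions were obtained by Glassey and Strauss \cite{GS} for the Boltzmann equation with cut-off, by Strain and Guo \cite{SG} for the Landau--Maxwell system, and in \cite{JS} for the Boltzmann equation without cut-off. For massless particles, Strain, Taylor and Velozo Ruiz \cite{STV} proved the stability of equilibria and of vacuum for the Boltzmann equation on FLRW spacetimes; see also \cite{LNST}.

For large data, Dudy\'nski and Ekiel-Je\.zewska \cite{DE} constructed renormalized solutions with cut-off. Strain and Taskovi\'c \cite{ST} constructed weak solutions of the spatially homogeneous relativistic Landau equation. Henderson, Snelson, Tarfulea and Taskovi\'c \cite{HSTT1,HSTT2} proved regularity and lower bounds for the inhomogeneous equation, conditional on a priori bounds.

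\subsubsection{On the Newtonian equations}
Renormalized solutions were introduced by DiPerna and Lions \cite{DL}. For long-range forces, the work of Lions \cite{Li}, Villani \cite{V96}, and Alexandre and Villani \cite{AV1,AV2} gives renormalized solutions with a defect measure. For fermions the exclusion principle supplies an $L^\infty$ bound. This yields distributional solutions \cite{Sa} and, by the recent theorem of Golding and Henderson \cite{GH}, smooth ones. For classical statistics there are continuation criteria \cite{GHS}, and singularities form for very hard potentials \cite{BCG}.

Guillen and Silvestre \cite{GuS} discovered that the Fisher information decreases along the homogeneous Landau equation, and Imbert, Silvestre and Villani \cite{ISV} extended this to the Boltzmann equation. The Fisher information is not preserved by transport, so these results do not pass to inhomogeneous solutions. Our functionals also contain a momentum derivative of $\log F$, but transport preserves them exactly.

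\section{Statement of the main results and strategies}

\subsection{Notations}
The torus has volume one, and $B_R$ is the ball of radius $R$ in $\R^3_p$. We write $A\lesssim B$ for $A\le CB$. We set
\[
\omega=\frac{p}{|p|},\qquad d\mu=\frac{dp}{|p|},\qquad X=p\cdot\nabla_p .
\]
Thus $\int XG\,dp=-3\int G\,dp$ and $\int XG\,d\mu=-2\int G\,d\mu$. The norm of $L^2(dp)$ is $|\cdot|_2$, and the norm of $L^q(dx\,dp)$ is $\|\cdot\|_q$. The moments of $F(p)\ge0$ are
\[
m=\int F\,d\mu,\qquad n=\int F\,dp,\qquad j=\int\omega F\,dp,\qquad E=\int|p|F\,dp .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
n^2\le mE,\qquad \int_{B_\epsilon}F\,d\mu\le\sqrt{4\pi\epsilon}\,|F|_2,\qquad m\le\sqrt{4\pi}\,|F|_2+n .
\end{equation}
We put $U[F]=(m,n,j)$. Unless $F=0$, this vector lies in $\cU=\{m>0,\ n>|j|\}\subset\R^5$.

\subsection{The collision operator}
For $M=0$ and $\omega_*=q/|q|$ we have
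\[
\mathbb K=(1-\omega\cdot\omega_*)I+\omega\otimes\omega_*+\omega_*\otimes\omega,\qquad \nabla_q\cdot\mathbb K=2\omega/|q| .
\]
Hence $Q(F,F)=Q_{U[F]}F$, where for $U=(m,n,j)$
\[
Q_UG=\nabla_p\cdot(A_U\nabla_pG+2m\omega G),\qquad A_U=(n-j\cdot\omega)I+\omega\otimes j+j\otimes\omega .
\]
Since $\nabla_p\cdot A_U=2j/|p|$, the weak form is
\begin{equation}\label{weak}
\langle Q_UG,\varphi\rangle=\int G\,L_U\varphi\,d\mu,\qquad L_U\varphi=|p|A_U:\nabla^2\varphi+2j\cdot\nabla\varphi-2mX\varphi .
\end{equation}
In particular
\begin{equation}\label{inv}
L_U1=0,\qquad L_U|p|=2n-2m|p|,\qquad L_Up=2j-2mp .
\end{equation}
For $U\in\cU$ the J\"uttner equilibrium with moments $U$ is
\begin{equation}\label{J}
J_U=\Lambda e^{-b(p)},\qquad b(p)=\frac{2m(n|p|-j\cdot p)}{n^2-|j|^2},\qquad \Lambda=\frac{m^3}{\pi(n^2-|j|^2)} .
\end{equation}
When $F$ is given, $J$ and $\Lambda$ refer to $U=U[F]$, and both are zero if $F=0$.

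\subsection{Functionals and spaces}
For $F>0$ define
\begin{equation}\label{y}
y=\log F-X\log F,\qquad \cS_\Phi[F]=\int F\,\Phi(y)\,dp .
\end{equation}
At an equilibrium $y$ is the constant $\log\Lambda$. The choice $\Phi(y)=y$ gives $\int F\log F\,dp+3n$. We write $\cS$ for the choice $\Phi=\exp$, that is,
\[
\cS[F]=\int F^2\exp\Big(-\frac{p\cdot\nabla_pF}{F}\Big)dp,
\]
with the integrand set to zero where $F=0$. The distance to local equilibrium is measured by
\begin{equation}\label{R}
\cR[F]=m\int\Big[(F-J)^2+\Lambda\big(\sqrt F-\sqrt J\big)^2\Big]d\mu .
\end{equation}

We call $F_0(x,p)\ge0$ \emph{admissible} if it is not zero, $XF_0$ is locally integrable on $\{p\ne0\}$, and
\[
\iint\big[(1+|p|)F_0+F_0^2\big]dp\,dx+\int\cS[F_0]\,dx<\infty .
\]
This involves no smallness, and no regularity in $x$ or $\omega$. For example, $F_0$ is admissible if it is comparable to $(1+|p|)^{-k}$ for some $k>4$ and $|XF_0|\lesssim F_0$. So is every local equilibrium with parameters in a compact subset of $\cU$. So is every positive $F_0=J_U+\sqrt{J_U}f_0$ with $f_0\in C_c^\infty$ of any amplitude.

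\begin{theorem}[Main Theorem]\label{MAIN}
Let $M=0$ and let $F_0$ be admissible. Then there is a weakly continuous function $F:[0,\infty)\to L^2(\T^3\times\R^3)$, with $F\ge0$ and $F(0)=F_0$, that has the following properties.

(i) The function $(m+n)F/|p|$ is integrable on $(0,T)\times\T^3\times B_R$ for all $T$ and $R$. Thus each term of \eqref{weak} is integrable. Equation \eqref{RL} holds in the sense of distributions: for all $\psi\in C_c^\infty((0,\infty)\times\T^3\times\R^3)$,
\begin{equation}\label{sol}
\iiint F\Big(\partial_t\psi+\omega\cdot\nabla_x\psi+\frac{L_{U[F]}\psi}{|p|}\Big)dp\,dx\,dt=0 .
\end{equation}

(ii) For every $t\ge0$,
\begin{equation}\label{apriori}
e^{3/2}\|F(t)\|_2^2+\frac15\int_0^t\!\!\int_{\T^3}\cR[F]\,dx\,ds\le\int_{\T^3}\cS[F_0]\,dx .
\end{equation}
The particle number $\|F(t)\|_1$ is conserved. The energy $\iint|p|F$ and the entropy $\iint F\log F$ do not exceed their initial values.

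(iii) Let $\mathcal J$ be the set of constant equilibria $J_U$ with $n=\|F_0\|_1$. Then
\[
\lim_{t\to\infty}\ \inf_{J_U\in\mathcal J}\int_t^{t+1}\|F(s)-J_U\|_1\,ds=0 .
\]
\end{theorem}

If $Q$ is replaced by $Q/\varepsilon$, we apply the theorem to $F/\varepsilon$. Then \eqref{apriori} holds with $1/(5\varepsilon)$ in place of $1/5$, so the $L^2$ bound is independent of the Knudsen number.

\begin{remark}
The theorem does not give uniqueness, smoothness, or exact conservation of energy and momentum. The scalings $F\mapsto\lambda F(\lambda t,\lambda x,p)$ and $F\mapsto\lambda F(t,x,\lambda p)$ single out $L^3$ as the critical space. Our bound lies between the entropy and that space, and Proposition \ref{sharp} shows that the exponent cannot be raised within the family \eqref{y}. The condition $M=0$ is essential to the proof. Admissibility restricts steep decay in $|p|$, and it fails for Gaussian tails.
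\end{remark}

\subsection{Main estimates}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. We regard functions of $p$ as functions of $\xi\in\mathbb C^2=\R^4$ through the Hopf map $p_i=\xi^*\sigma_i\xi$, for which $|p|=|\xi|^2$. We call $F>0$ \emph{regular} if $u=\log F$ and $y$ are bounded above, belong to $W^{2,5}_{loc}(\R^4_\xi)$, and satisfy
\[
\int_{\R^4}F\,(1+|u|+|y|)\big(1+|\xi|^2+|\nabla u|^2+|\nabla y|^2+|\nabla^2u|+|\nabla^2y|\big)d\xi<\infty .
\]
This condition serves only to justify integrations by parts. For regular $F$, and with $Q=Q(F,F)$, the rate at which collisions decrease $\cS_\Phi$ is
\begin{equation}\label{Ddef}
\cD_\Phi[F]=-\int\Big[\Phi(y)\,Q+\Phi'(y)\Big(Q-F\,X\frac QF\Big)\Big]dp .
\end{equation}
The operator $X$ commutes with $\partial_t+\omega\cdot\nabla_x$. Therefore a regular classical solution, for which one may differentiate under the integral, satisfies
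\begin{equation}\label{local}
\partial_t\int F\Phi(y)\,dp+\nabla_x\cdot\int\omega F\Phi(y)\,dp=-\cD_\Phi[F].
\end{equation}

\begin{theorem}[H-theorems]\label{Hthm}
Let $\Phi\in C^2(\R)$ satisfy $\Phi'>0$ and $0\le\Phi''\le\Phi'$. For every regular $F$,
\[
\cD_\Phi[F]\ge2\Big(\int F\Phi'(y)\,d\mu\Big)\int F\log\frac FJ\,d\mu\ge0 .
\]
\end{theorem}

\begin{theorem}[Coercivity]\label{coer}
For every regular $F$ we have $\cD_{\exp}[F]\ge\frac15\cR[F]$.
\end{theorem}

\begin{proposition}[Sharpness]\label{sharp}
If $\Phi(y)=e^{\alpha y}$ with $\alpha>1$, then $\cD_\Phi[F]<0$ for some regular $F$.
\end{proposition}

These statements are pointwise in $(t,x)$. The sign in \eqref{local} therefore survives multiplication of $Q$ by any nonnegative function of $(t,x)$, such as a variable Coulomb logarithm.

For the upper bounds, fix a smooth nonincreasing $\phi$ with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. Put $\varphi_R(p)=\phi(|p|/R)$. Let $\cR_R[F]$ be the part of \eqref{R} coming from $|p|\ge R$.

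\begin{proposition}\label{upper}
Let $F(p)\ge0$ have finite $n$, $E$ and $|F|_2$. For $\varphi\in C_c^\infty(B_R)$,
\begin{align}
|\langle Q(F,F),\varphi\rangle|&\le C_R\|\varphi\|_{C^2}\sqrt{(m+E)\cR[F]},\label{U1}\\
(m+n)\int_{B_R}F\,d\mu&\le C_R\Big(|F|_2^2+\sqrt{(m+E)\cR[F]}\Big),\label{U2}\\
\langle Q(F,F),\varphi_R\rangle&\ge-C\sqrt{E\,\cR_R[F]} .\label{U3}
\end{align}
The constant in \eqref{U3} does not depend on $R$.
\end{proposition}

\subsection{Main difficulties and our strategy}
A Lyapunov functional for \eqref{RL} has to be compatible with transport, and it has to be stationary under collisions near every local equilibrium. The norm $\int F^2$ passes the first test and fails the second. Massless particles with the same direction travel together whatever their energy, so any functional of the profile $r\mapsto F(r\omega)$ passes the first test. The quantity $y$ is the intercept at $r=0$ of the tangent line to $\log F(r\omega)$. It is constant at equilibria, and there $\cS_\Phi=n\Phi(\log\Lambda)$. So \eqref{y} is a kinetic version of the generalized entropies of gas dynamics \cite{Ha}.

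The main difficulty is the sign of $\cD_\Phi$. The usual symmetrization in $p$ and $q$ is lost, because the weight $\Phi'(y)$ differs for the two colliding particles. We use instead the Kustaanheimo--Stiefel variables \cite{KS}, in which $|p|Q_U$ is an Ornstein--Uhlenbeck operator. This is reminiscent of the reduction for Newtonian Maxwell molecules \cite{V98}. The factor $|p|$ and the derivative in $y$ produce several terms without a sign. They combine into the Fisher information of the \emph{tilted} density $F\Phi'(y)$ and one remainder. The logarithmic Sobolev inequality absorbs that remainder with nothing to spare in the constant.

Two difficulties remain in the existence proof. First, the usual regularizations of $Q$ do not respect this exact structure. We keep $Q$ unchanged, up to a scalar factor, and use an implicit time discretization and the convexity of $\cS$. Second, \eqref{U2} bounds the nonlinear terms only in $L^1$, so they might concentrate. As in \cite{AV1}, we show that the limit is a supersolution and that it conserves particles. Estimates \eqref{U2} and \eqref{U3} then force the defect to vanish.

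\subsection{Outline of the article}
Proposition \ref{upper} is proved in \secref{sec:upper}. Theorems \ref{Hthm} and \ref{coer} and Proposition \ref{sharp} are proved in \secref{sec:coer}. Theorem \ref{MAIN} is proved in \secref{sec:exist}. The three lemmas below are proved in \secref{sec:spinor} and \secref{sec:prelim}.

\subsection{Preliminary lemmas}
On $\R^4_z$ let
\[
d\gamma=\pi^{-2}e^{-|z|^2}dz,\qquad \cL=\Delta-2z\cdot\nabla,\qquad \cL^*G=\nabla\cdot(\nabla G+2zG).
\]
We will use Gross's logarithmic Sobolev inequality \cite{Gr}: if $\rho\ge0$ and $Z=\int\rho\,d\gamma$, then
\begin{equation}\label{LSI}
\int\frac{|\nabla\rho|^2}{\rho}\,d\gamma\ge4\int\rho\log\frac\rho Z\,d\gamma .
\end{equation}

\begin{lemma}[Spinor representation]\label{spinor}
For $U\in\cU$ there is an invertible complex linear change of variables $\xi\mapsto z$, continuous in $U$, under which
\[
b(p)=|z|^2,\qquad X=\tfrac12z\cdot\nabla_z,\qquad \int GJ_U\,d\mu=m\int G\,d\gamma,
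\]
\[
L_U=\tfrac m2\cL,\qquad |p|Q_U=\tfrac m2\cL^* .
\]
Moreover $U[J_U]=U$ and $Q_UJ_U=0$. If $J_U=e^{-|p|}$, then $z=\xi$.
\end{lemma}

Let $W=(1+|p|)^{-5}$. Let $\cN$ be the class of measurable $G(p)$ with $C^{-1}W\le G\le CW$ and $|XG|\le CW$ for some $C$.

\begin{lemma}[Resolvent]\label{res}
For each compact $K\subset\cU$ there is $\tau_K>0$ with the following property. For $G\in\cN$, $U\in K$ and $0\le\tau\le\tau_K$, the equation
\begin{equation}\label{reseq}
|p|(F-G)=\tfrac{\tau m}2\cL^*F\quad\text{in }\cD'(\R^4)
\end{equation}
has a unique solution with $F/W$ bounded. This solution belongs to $\cN$, and it is regular if $\tau>0$. For fixed $G$, the moments $U[F]$ are continuous in $(U,\tau)$.
\end{lemma}

The last lemma is a variant of the averaging lemmas of \cite{GLPS,PS}.

\begin{lemma}[Averaging]\label{avg}
Let $I$ be a bounded open interval and let $f_k\rightharpoonup f$ in $L^2(I\times\T^3\times\R^3)$. Suppose that for each $\varphi\in C_c^\infty(\R^3\setminus\{0\})$ the sequence $\int\varphi\,(\partial_t+\omega\cdot\nabla_x)f_k\,dp$ is precompact in $W^{-1,5/4}_{loc}(I\times\T^3)$. Then $\int f_k\varphi\,dp\to\int f\varphi\,dp$ in $L^1(I\times\T^3)$ for each such $\varphi$.
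\end{lemma}

\section{Main upper bound estimates}\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{upper}]
We may assume $F\ne0$. Write $\cR=\cR[F]$. By \eqref{R}, $\int(F-J)^2d\mu\le\cR/m$. By \eqref{CS}, $(m+n)^2/m\le2(m+E)$. Hence
\begin{equation}\label{FJ}
(m+n)\int_{B_R}|F-J|\,d\mu\le C_R\sqrt{(m+E)\cR}.
\end{equation}
Since $Q_UJ_U=0$, we have
\begin{equation}\label{FJ2}
\langle Q(F,F),\varphi\rangle=\int(F-J)L_U\varphi\,d\mu .
\end{equation}
Also $|L_U\varphi|\le C_R\|\varphi\|_{C^2}(m+n)$. This proves \eqref{U1}.

For \eqref{U2} it remains to estimate $(m+n)\int_{B_R}J\,d\mu$. Take the third axis along $j$, and put $p_\pm=|p|\pm p_3$ and $N_\pm=n\pm|j|$. With $\theta$ the azimuth,
\[
d\mu=\tfrac12dp_+dp_-d\theta,\qquad b=\frac{mp_+}{N_+}+\frac{mp_-}{N_-},\qquad \Lambda=\frac{m^3}{\pi N_+N_-}.
\]
Consider $P=\{N_+\le mp_+\le2N_+,\ mp_-\le N_-\}$. It has $\mu(P)=m/\Lambda$. On $P$ we have $J\ge e^{-3}\Lambda$ and $|p|\ge N_+/(2m)$. Therefore
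\[
e^{-6}m\Lambda\le\int_PJ^2d\mu\le\frac{4m}{N_+}|F|_2^2+\frac{2\cR}m .
\]
So either $m\Lambda\lesssim\cR/m$ or $\Lambda N_+\lesssim|F|_2^2$. In the first case $\int J^2d\mu=m\Lambda/4\lesssim\cR/m$, and we argue as in \eqref{FJ}. In the second case we use $p_\pm\le2R$ on $B_R$ and $n\le N_+$ to get
\[
(m+n)\int_{B_R}J\,d\mu\le2\pi R\Lambda(m+n)\min\{2R,N_+/m\}\le C_R\Lambda N_+\le C_R|F|_2^2 .
\]

For \eqref{U3}, note that $L_U\varphi_R=O(n/R)+2m|X\varphi_R|$, and that it is supported in $S_R=\{R\le|p|\le2R\}$. By \eqref{FJ2},
\[
-\langle Q(F,F),\varphi_R\rangle\lesssim\frac nR\int_{S_R}|F-J|\,d\mu+m\int_{S_R}(J-F)_+d\mu .
\]
As $\mu(S_R)=6\pi R^2$, the first term is $\lesssim n\sqrt{\cR_R/m}\le\sqrt{E\cR_R}$. For the second we use $(J-F)_+\le2\sqrt J\,|\sqrt F-\sqrt J|$. This bounds it by $2\sqrt{m^2\cR_R/\Lambda}$. Finally $m^2/\Lambda\le\pi n^2/m\le\pi E$.
\end{proof}

\section{Main coercive estimates}\label{sec:coer}

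In this section $F$ is regular, and we use the variable $z$ of Lemma \ref{spinor} for $U=U[F]$. Gradients are taken in $z$. Set
\[
g=F/J,\qquad h=\log g,\qquad \eta=h-Xh,\qquad w=\Phi'(y),\qquad w'=\Phi''(y).
\]
Since $Xb=b$, we have $\eta=y-\log\Lambda$, and so $\nabla w=w'\nabla\eta$. The functions $F$ and $J$ have the same moments, so $\int g\,d\gamma=1$ and $\int|z|^2g\,d\gamma=2$. It follows that $\int gXh\,d\gamma=\int(|z|^2-2)g\,d\gamma=0$, that is,
\begin{equation}\label{mean}
\int g\eta\,d\gamma=\int g\log g\,d\gamma=\frac1m\int F\log\frac FJ\,d\mu\ge0 .
\end{equation}

\subsection{The dissipation identity}

\begin{lemma}\label{identity}
Let $\Phi\in C^2(\R)$, with $\Phi'$ and $\Phi''$ bounded on each half-line $(-\infty,c]$. Then
\begin{equation}\label{ID}
\cD_\Phi[F]=\frac{m^2}2\int g\Big[w|\nabla h|^2+2w'\nabla h\cdot\nabla\eta+w'|\nabla\eta|^2-4w(h-\eta)\Big]d\gamma .
\end{equation}
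\end{lemma}

\begin{proof}
We have $\cL^*(Jg)=J\cL g$. Hence $Q/F=m\kappa/(2|p|)$, where $\kappa=\cL g/g=\cL h+|\nabla h|^2$. Since $X|p|^{-1}=-|p|^{-1}$, definition \eqref{Ddef} becomes
\begin{equation}\label{ID1}
\cD_\Phi[F]=-\frac{m^2}2\int g\big[\Phi(y)\kappa+w(2\kappa-X\kappa)\big]d\gamma .
\end{equation}
Now $\cL=\Delta-4X$ and $X\Delta=\Delta X-\Delta$, while $X|\nabla h|^2=2\nabla h\cdot\nabla Xh-|\nabla h|^2$. Therefore
\[
\kappa-X\kappa=\cL\eta+\Delta h+2\nabla h\cdot\nabla\eta .
\]
Inserting $\Delta h=\cL h+4(h-\eta)$, we obtain
\begin{equation}\label{ID2}
2\kappa-X\kappa=\cL\eta+2\nabla h\cdot\nabla\eta+2\cL h+|\nabla h|^2+4(h-\eta).
\end{equation}
We integrate by parts, using $\int f_1\cL f_2\,d\gamma=-\int\nabla f_1\cdot\nabla f_2\,d\gamma$:
\begin{align*}
\int g\Phi(y)\kappa\,d\gamma&=-\int gw\,\nabla h\cdot\nabla\eta\,d\gamma,\\
\int gw\,\cL\eta\,d\gamma&=-\int g\big[w\nabla h\cdot\nabla\eta+w'|\nabla\eta|^2\big]d\gamma,\\
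2\int gw\,\cL h\,d\gamma&=-2\int g\big[w|\nabla h|^2+w'\nabla h\cdot\nabla\eta\big]d\gamma .
\end{align*}
Each step integrates the divergence of a vector field which, by regularity, is in $L^1(\R^4)$ together with its divergence. When these formulas and \eqref{ID2} are inserted in \eqref{ID1}, the terms $w\nabla h\cdot\nabla\eta$ cancel and \eqref{ID} remains.
\end{proof}

\subsection{The H-theorems}

\begin{proof}[Proof of Theorem \ref{Hthm}]
Let $\rho=gw$ and $Z=\int\rho\,d\gamma$. Since $0\le w'\le w$,
\begin{align*}
\frac{|\nabla\rho|^2}\rho&=g\Big[w|\nabla h|^2+2w'\nabla h\cdot\nabla\eta+\frac{w'^2}w|\nabla\eta|^2\Big]\\
&\le g\Big[w|\nabla h|^2+2w'\nabla h\cdot\nabla\eta+w'|\nabla\eta|^2\Big].
\end{align*}
By \eqref{LSI}, and by Jensen's inequality for the probability measure $g\,d\gamma$,
\[
\int\frac{|\nabla\rho|^2}\rho\,d\gamma\ge4\int gwh\,d\gamma+4\int gw\log\frac wZ\,d\gamma\ge4\int gwh\,d\gamma .
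\]
This cancels the term $-4wh$ in \eqref{ID} and leaves
\begin{equation}\label{key}
\cD_\Phi[F]\ge2m^2\int gw\eta\,d\gamma .
\end{equation}
As $w$ is a nondecreasing function of $\eta$, Chebyshev's integral inequality gives $\int gw\eta\,d\gamma\ge Z\int g\eta\,d\gamma$. The theorem follows from \eqref{mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coer}]
Now $w=\Lambda e^\eta$. Put $\Psi(\eta)=e^\eta-1-\eta\ge0$. From \eqref{key}, \eqref{mean} and $\eta e^\eta\ge e^\eta-1$, we get
\begin{equation}\label{key2}
\cD_{\exp}[F]\ge2m\Lambda\int F\Psi(\eta)\,d\mu+2m\Lambda\int F\log\frac FJ\,d\mu .
\end{equation}
Let $f=F/\Lambda$, so that $f\eta=f\log f-Xf$. An integration by parts gives
\[
\int(f-1)_+f\eta\,d\mu=\int(f-1)_+f\log f\,d\mu+\int(f-1)_+^2d\mu .
\]
For $f\ge1$, Young's inequality $f\eta\le e^\eta+f\log f-f$ implies
\[
(f-1)\eta\le\Psi(\eta)+f\log f-f+1\le\Psi(\eta)+(f-1)\log f .
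\]
Multiplying by $f$ and comparing with the previous identity, we find $\int(f-1)_+^2d\mu\le\int f\Psi(\eta)\,d\mu$. Also $F\log(F/J)-F+J\ge(\sqrt F-\sqrt J)^2$. Thus \eqref{key2} yields
\[
\cD_{\exp}[F]\ge2m\int\Big[(F-\Lambda)_+^2+\Lambda\big(\sqrt F-\sqrt J\big)^2\Big]d\mu .
\]
Recall that $J\le\Lambda$. Where $F\le4\Lambda$ we have $(F-J)^2\le9\Lambda(\sqrt F-\sqrt J)^2$. Where $F>4\Lambda$ we have $0\le F-J\le\frac43(F-\Lambda)$. Hence $\cR[F]\le5\cD_{\exp}[F]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
For $a\in C_c^\infty(0,\infty)$ let $\tilde a=a-ra'$, and consider
\[
\log F_k=-|p|+k^{-1}a(|p|)\sin(k\omega_1).
\]
Then $y=k^{-1}\tilde a\sin(k\omega_1)\to0$ uniformly, and $U[F_k]\to U[e^{-|p|}]$. Up to errors $o(1)(1+|\xi|^2)$,
\[
\nabla h=a\cos(k\omega_1)\nabla_\xi\omega_1,\qquad \nabla\eta=\tilde a\cos(k\omega_1)\nabla_\xi\omega_1,\qquad h-\eta=0 .
\]
The function $|\nabla_\xi\omega_1|^2$ is homogeneous of degree $-1$ in $p$. So \eqref{ID} gives, with some $c>0$,
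\[
\lim_{k\to\infty}\cD_\Phi[F_k]=c\int_0^\infty\big(a^2+2\alpha a\tilde a+\alpha\tilde a^2\big)e^{-r}dr .
\]
For $a=r^{1+1/\alpha}$ we have $\tilde a=-a/\alpha$, and the bracket equals $(1/\alpha-1)a^2<0$. The integral stays negative when this $a$ is cut off smoothly near $0$ and $\infty$.
\end{proof}

\section{Global existence}\label{sec:exist}

We will use two properties of the functionals. First, let $\Phi$ be convex and increasing, with Legendre transform $\Phi^*$. Then
\[
F\Phi(y)=\sup_{w>0}\big[w(F\log F-XF)-\Phi^*(w)F\big],
\]
so the integrand of $\cS_\Phi$ is convex in $(F,XF)$. Second, for $F\in\cN$ we have $-\int FXF\,dp=\frac32|F|_2^2$. The inequality $e^s\ge e^{3/2}(s-\frac12)$ then gives
\begin{equation}\label{L2}
\cS[F]\ge e^{3/2}|F|_2^2 .
\end{equation}
For $\lambda>0$ we set
\[
\beta(s)=\frac s{1+s/\lambda},\qquad \zeta(s)=\beta(s)-s\beta'(s).
\]
The function $\beta$ is bounded, concave and $1$-Lipschitz. Both $s-\beta(s)$ and $\zeta(s)$ lie between $0$ and $\min\{s,s^2/\lambda\}$.

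\subsection{The collision step}

\begin{lemma}\label{step}
Let $\chi:\cU\to[0,1]$ be continuous with compact support $K$, let $0<\delta\le\tau_K$, and let $G\in\cN$. There is $F\in\cN$ such that
\begin{equation}\label{stepeq}
F-G=\delta c\,Q(F,F),\qquad c=\chi(U[F]).
\end{equation}
It has the same $n$ and $E$ as $G$, and it satisfies
\begin{equation}\label{stepH}
\int F\log F\,dp\le\int G\log G\,dp,\qquad \cS[F]+\frac{\delta c}5\cR[F]\le\cS[G].
\end{equation}
For $0\le\varphi\in C_c^\infty(\R^3)$, and with $U=U[F]$,
\begin{equation}\label{stepren}
\int\big(\beta(F)-\beta(G)\big)\varphi\,dp\ge\delta c\int\big[\beta(F)L_U\varphi-4m\zeta(F)\varphi\big]d\mu .
\end{equation}
\end{lemma}

\begin{proof}
For $U\in K$ let $F_U$ solve \eqref{reseq} with $\tau=\delta\chi(U)$. For $U\in\R^5\setminus K$ let $F_U=G$. By Lemma \ref{res}, the map $U\mapsto U[F_U]$ is continuous and bounded on $\R^5$. Brouwer's theorem gives a fixed point, and hence \eqref{stepeq}.

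If $c=0$ there is nothing more to prove. Otherwise $F$ is regular. We test \eqref{stepeq} with $1$ and $|p|$, which the decay of $F$ permits. By \eqref{inv}, $n$ and $E$ are unchanged. Convexity and \eqref{Ddef} give
\[
\cS_\Phi[G]\ge\cS_\Phi[F]+\delta c\,\cD_\Phi[F].
\]
Theorem \ref{Hthm} with $\Phi(y)=y$ and Theorem \ref{coer} now give \eqref{stepH}. Finally, concavity gives $\beta(F)-\beta(G)\ge\beta'(F)(F-G)$, and
\[
\beta'(F)\cL^*F=\cL^*\beta(F)-\beta''(F)|\nabla F|^2-8\zeta(F)\ge\cL^*\beta(F)-8\zeta(F).
\]
This proves \eqref{stepren}.
\end{proof}

\subsection{Approximate solutions}
We first choose data $F_{0,k}$ that belong to $\cN$ uniformly in $x$, such that
\begin{equation}\label{data}
\begin{gathered}
\|(1+|p|)(F_{0,k}-F_0)\|_1+\|F_{0,k}-F_0\|_2\to0,\\
\limsup_k\int\cS[F_{0,k}]\,dx\le\int\cS[F_0]\,dx .
\end{gathered}
\end{equation}
To do so, let $\tilde F=\max\{W/k,\min\{F_0,kW\}\}$. Where $\tilde F\ne F_0$ we have $-X\tilde F/\tilde F\le5$. There the integrand of $\cS[\tilde F]$ is at most $e^5(F_0^2\mathbf 1_{F_0>kW}+W^2/k^2)$, whose integral tends to zero. Then let
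\[
F_{0,k}(x,p)=\int\tilde F(x,e^sp)\,\vartheta_k(s)\,ds,
\]
where $\vartheta_k$ is a smooth mollifier with sufficiently small support. This function is in $\cN$ uniformly in $x$. By convexity, $\cS[F_{0,k}]\le\cS[\tilde F]\int e^{-3s}\vartheta_k\,ds$. This gives \eqref{data}.

Next choose cutoffs $\chi_k$ as in Lemma \ref{step}, equal to one on compact sets that exhaust $\cU$. Choose corresponding time steps $\delta=\delta_k\to0$. Fix $k$ and let $F^0=F_{0,k}$. Given $F^{l-1}$, we define $F^l$ in three steps.

\emph{Transport.} Let $G^l(x,p)=\int_0^\infty e^{-s}F^{l-1}(x-s\delta\omega,p)\,ds$. Then
\begin{equation}\label{transport}
G^l+\delta\,\omega\cdot\nabla_xG^l=F^{l-1}.
\end{equation}

\emph{Averaging.} Let $\bar G^l$ be the average of $G^l$ over the cubes of a grid in $\T^3$. We take the grid so fine that $\|\bar G^l-G^l\|_1\le\delta^2$.

\emph{Collision.} In each of the finitely many cubes, let $F^l$ be given by Lemma \ref{step} with $G=\bar G^l$ and $\chi=\chi_k$.

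The first two steps commute with $X$ and preserve membership of $\cN$ uniformly in $x$. They conserve the total number and energy. By Jensen's inequality they do not increase $\int\cS\,dx$ or the entropy $\mathcal H=\iint F\log F$. Moreover \eqref{transport} gives $\iint(F^{l-1}-G^l)\log G^l=0$, so Pinsker's inequality yields
\[
\mathcal H[F^{l-1}]-\mathcal H[G^l]=\iint F^{l-1}\log\frac{F^{l-1}}{G^l}\ge\frac{\|F^{l-1}-G^l\|_1^2}{2\|F^0\|_1}.
\]
The entropy is bounded below in terms of the number and the energy. Hence, uniformly in $k$,
\begin{equation}\label{jumps}
\sum_l\|G^l-F^{l-1}\|_1^2\le C,\qquad\text{and so}\qquad \delta\sum_{l\le T/\delta}\|G^l-F^{l-1}\|_1\le C\sqrt{T\delta}.
\end{equation}

On $((l-1)\delta,l\delta]$ put $F_k=F^l$ and $G_k=G^l$, and let $\hat F_k$ be the linear interpolant between $F^{l-1}$ and $F^l$. Write $U_k=U[F_k]$ and $c_k=\chi_k(U_k)$. Then
\begin{equation}\label{approx}
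\partial_t\hat F_k+\omega\cdot\nabla_xG_k=c_kQ(F_k,F_k)+r_k,\qquad \|r_k(t)\|_1\le\delta_k .
\end{equation}
By \eqref{stepH}, \eqref{L2} and the convexity of the norm,
\begin{equation}\label{apriorik}
e^{3/2}\|\hat F_k(t)\|_2^2+\frac15\int_0^t\!\!\int c_k\cR[F_k]\,dx\,ds\le\int\cS[F_{0,k}]\,dx .
\end{equation}
The functions $F_k$ and $G_k$ are also bounded in $L^\infty_tL^2_{x,p}$.

\subsection{Compactness}\label{sec:comp}
We pass to subsequences without relabelling, and $T>0$ is arbitrary. By \eqref{CS}, the moments of $F_k$ satisfy $\int(m+E)\,dx\le C$. Then \eqref{U1} and \eqref{apriorik} show that, for $\varphi\in C_c^\infty(\R^3)$,
\begin{equation}\label{Qbound}
c_k\langle Q(F_k,F_k),\varphi\rangle\quad\text{is bounded in }L^2((0,\infty);L^1(\T^3)).
\end{equation}
The same holds for test functions depending on $x$. By \eqref{approx} and the Arzel\`a--Ascoli theorem, $\hat F_k(t)\rightharpoonup F(t)$ in $L^2$ for every $t$. The limit is nonnegative and weakly continuous, and $F(0)=F_0$. The energy bound makes this convergence weak in $L^1$ as well. So the particle number is conserved. The energy and entropy inequalities follow from \eqref{data} and lower semicontinuity.

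On each time step, $F^l-G^l=\delta(c_kQ(F_k,F_k)+r_k)$. Together with \eqref{jumps} and \eqref{Qbound}, this shows that
\[
\int(F_k-G_k)\varphi\,dp\to0,\qquad \int(F_k-\hat F_k)\varphi\,dp\to0\qquad\text{in }L^1((0,T)\times\T^3).
\]
These quantities are bounded in $L^2$, so they also tend to zero in $L^{5/4}$. In particular $F_k\rightharpoonup F$. If $\varphi$ vanishes near the origin, then $\omega\varphi$ is again a test function. Bounded subsets of $L^1$ are precompact in $W^{-1,5/4}_{loc}$ in four variables. So \eqref{approx} shows that $F_k$ satisfies the hypothesis of Lemma \ref{avg}. Small momenta are controlled by \eqref{CS}, and large momenta by the energy. We conclude that
\begin{equation}\label{Uconv}
U_k\to U:=U[F]\quad\text{in }L^1((0,T)\times\T^3)\text{ and almost everywhere}.
\end{equation}
At almost every $(t,x)$, either $U=0$, or $U\in\cU$ and $c_k=1$ for large $k$. Hence $c_kU_k\to U$ in $L^1$ too.

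By Egorov's theorem, the set $\{U\ne0\}$ is exhausted by sets $O$ on which $U_k\to U$ uniformly and $U$ stays in a compact subset of $\cU$. On $O\times\{\epsilon<|p|<1/\epsilon\}$, replacing $U_k$ by $U$ in the coefficients $m,\Lambda,J$ of \eqref{R} changes the integral by $o(1)$. For fixed coefficients the integrand is convex in $F$. Therefore
\[
\int_0^t\!\!\int\cR[F]\,dx\,ds\le\liminf_k\int_0^t\!\!\int c_k\cR[F_k]\,dx\,ds .
\]
Now \eqref{apriorik} and \eqref{data} give \eqref{apriori}, which completes part (ii). Applying \eqref{U2} to $F$, we obtain the integrability asserted in part (i).

\subsection{Removal of the defect}
Let $\mathfrak m$ be the distribution $\partial_tF+\omega\cdot\nabla_xF-Q(F,F)$ on $(0,\infty)\times\T^3\times\R^3$. It is well defined by \secref{sec:comp}. We must prove that $\mathfrak m=0$.

We first show that $\mathfrak m\ge0$. Concavity and \eqref{transport} give
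\[
\beta(G^l)-\beta(F^{l-1})+\delta\,\omega\cdot\nabla_x\beta(G^l)\ge0 .
\]
Also $\|\beta(\bar G^l)-\beta(G^l)\|_1\le\delta^2$. We add \eqref{stepren} to obtain, in distributions on $t>\delta$,
\begin{multline*}
\frac{\beta(F_k(t))-\beta(F_k(t-\delta))}\delta+\omega\cdot\nabla_x\beta(G_k)\\
\ge c_k\Big(Q_{U_k}\beta(F_k)-\frac{4m[F_k]}{|p|}\zeta(F_k)\Big)-|r_k| .
\end{multline*}
Let $\bar\beta$ and $\bar\zeta$ be weak-$*$ limits of $\beta(F_k)$ and $\zeta(F_k)$ in $L^\infty$. By \eqref{jumps}, $\beta(G_k)$ also converges to $\bar\beta$. The coefficients on the right are linear in $c_kU_k$, which converges strongly in $L^1$. Hence, for each test function $\psi\ge0$,
\[
-\iiint\bar\beta\,(\partial_t\psi+\omega\cdot\nabla_x\psi)\,dp\,dx\,dt\ge\iiint\big[\bar\beta L_U\psi-4m\bar\zeta\psi\big]d\mu\,dx\,dt .
\]
We have $0\le\bar\beta,\bar\zeta\le F$. The $L^2$ bound gives $\|F-\bar\beta\|_1+\|\bar\zeta\|_1\le C/\lambda$ for almost every $t$. Let $\lambda\to\infty$. Since $(m+n)F/|p|$ is locally integrable, dominated convergence shows that $\mathfrak m\ge0$. So $\mathfrak m$ is a nonnegative measure.

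Now let $0\le\theta\in C_c^\infty(0,\infty)$. By \eqref{U3},
\[
\langle\mathfrak m,\theta\varphi_R\rangle\le-\int\theta'\iint F\varphi_R\,dp\,dx\,dt+C\int\theta\int\sqrt{E\,\cR_R[F]}\,dx\,dt .
\]
Let $R\to\infty$. The first term tends to zero because the particle number is conserved. The second tends to zero by dominated convergence, since $E$ and $\cR[F]$ are integrable on the support of $\theta$. As $\varphi_R$ increases to one, $\mathfrak m=0$. This proves \eqref{sol} and completes part (i).

\subsection{Large time behavior}
Let $F_k$ now be any sequence of nonnegative solutions of \eqref{sol}. Assume that their number, energy and $L^2$ norm are uniformly bounded, and that $\int_0^\infty\!\int\cR[F_k]\,dx\,dt\to0$. We claim that a subsequence converges in $L^1((0,T)\times\T^3\times\R^3)$, for every $T$, to a solution $G$ of free transport with $G=J_{U[G]}$.

Let $G$ be a weak limit. By \eqref{U1}, $\langle Q(F_k,F_k),\varphi\rangle\to0$ in $L^1((0,T)\times\T^3)$, so $G$ solves free transport. As in \eqref{Uconv}, $U[F_k]\to U[G]$ in $L^1$ and almost everywhere. We may also assume that $\cR[F_k]\to0$ almost everywhere. At a point where $U[G]\in\cU$, it follows that $F_k\to J_{U[G]}$ in $L^2(d\mu)$. Since the densities $n$ converge, Scheff\'e's lemma gives convergence in $L^1(dp)$. Where $U[G]=0$, we have $F_k\to0$ in $L^1(dp)$. The distance in $L^1(dp)$ is dominated by $n[F_k]+n[G]$, which converges in $L^1$. The claim follows.

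Given $t_k\to\infty$, apply the claim to $F(\cdot+t_k)$, which is possible by \eqref{apriori}. Let $G$ be the limit, and let $\bar G(p)=\int G\,dx$, which does not depend on $t$. By the Riemann--Lebesgue lemma, $G(\cdot+k)\rightharpoonup\bar G$. The translates $G(\cdot+k)$ solve \eqref{sol} and have $\cR=0$. So the claim applies to them as well, and a subsequence converges strongly. But free transport keeps $\|G(t)-\bar G\|_1$ constant. Hence $G=\bar G\in\mathcal J$. Since the sequence $t_k$ was arbitrary, part (iii) holds. This completes the proof of Theorem \ref{MAIN}. \qed

\section{Spinor representation}\label{sec:spinor}

\begin{proof}[Proof of Lemma \ref{spinor}]
Let $\mathbf N=nI+j\cdot\sigma$. This Hermitian matrix has eigenvalues $n\pm|j|>0$, and we also view it as a real symmetric matrix on $\R^4$. We have $\nabla_\xi p_i=2\sigma_i\xi$ and
\[
\sigma_i\sigma_l\sigma_k+\sigma_k\sigma_l\sigma_i=2(\delta_{il}\sigma_k+\delta_{kl}\sigma_i-\delta_{ik}\sigma_l).
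\]
Therefore
\begin{align*}
\tfrac14\mathbf N\nabla_\xi p_i\cdot\nabla_\xi p_k&=\tfrac12\xi^*(\sigma_i\mathbf N\sigma_k+\sigma_k\mathbf N\sigma_i)\xi=|p|(A_U)_{ik},\\
\tfrac14\mathbf N:\nabla_\xi^2p_i&=\operatorname{tr}_{\mathbb C}(\mathbf N\sigma_i)=2j_i .
\end{align*}
Also $X=\frac12\xi\cdot\nabla_\xi$. By the chain rule and \eqref{weak},
\[
L_U=\tfrac14\mathbf N:\nabla_\xi^2-m\,\xi\cdot\nabla_\xi .
\]
Put $z=\sqrt{2m}\,\mathbf N^{-1/2}\xi$. Then $L_U=\frac m2\cL$. Since $\mathbf N^{-1}=(nI-j\cdot\sigma)/(n^2-|j|^2)$, we also have $|z|^2=b(p)$.

The Hopf map sends $d\xi$ to $\frac\pi4d\mu$. Indeed, both measures are rotation invariant and homogeneous of degree two in $p$, and they agree on $e^{-|p|}$. As $dz=4m^2(n^2-|j|^2)^{-1}d\xi$, formula \eqref{J} gives $\int GJ_U\,d\mu=m\int G\,d\gamma$. Taking adjoints in \eqref{weak} gives $|p|Q_U=\frac m2\cL^*$, and so $Q_UJ_U=0$. The functions $|p|$ and $p$ are quadratic in $z$, so $\cL|p|$ and $\cL p$ have mean zero for $\gamma$. By \eqref{inv}, this says that $U[J_U]=U$. Finally, $J_U=e^{-|p|}$ corresponds to $j=0$ and $n=2m$, in which case $z=\xi$.
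\end{proof}

\section{Proofs of the preliminary lemmas}\label{sec:prelim}

\begin{proof}[Proof of Lemma \ref{res}]
The case $\tau=0$ is trivial. Let $a=\tau m/2>0$ and $P=|p|-a\cL^*$, so that \eqref{reseq} reads $PF=|p|G$. On functions of $b=|z|^2$ we have $\cL^*=4[b\partial_b^2+(2+b)\partial_b+2]$. For $W_i=(1+b/i)^{-i}$ with $i=4,5$, this gives
\[
\frac{\cL^*W_i}{W_i}=4b\Big[\frac{1+1/i}{(1+b/i)^2}-\frac{1-2/i}{1+b/i}\Big],\qquad\text{so}\qquad |\cL^*W_i|\le5bW_i .
\]
Uniformly for $U\in K$, the function $b$ is comparable to $|p|$, and $W_5$ is comparable to $W$. We choose $\tau_K$ so small that
\[
\tfrac12|p|W_i\le PW_i\le\tfrac32|p|W_i .
\]

Since $W_4$ is a positive supersolution, the comparison principle holds for $P$ on balls, and the Dirichlet problem is solvable in $W^{2,5}$ \cite[Chapter 9]{GT}. Let $C_1=\frac23\inf G/W_5$ and $C_2=2\sup G/W_5$. Solve on large balls with boundary values $C_1W_5$, and let the radius tend to infinity. This gives a solution with
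\begin{equation}\label{two}
C_1W_5\le F\le C_2W_5 .
\end{equation}
Every locally bounded distributional solution is in $W^{2,5}_{loc}$. The difference of two solutions that are $O(W)$ is $o(W_4)$ at infinity, so it vanishes by comparison with $\pm\epsilon W_4$. By uniqueness, $F$ is invariant under $\xi\mapsto e^{i\theta}\xi$, and so it is a function of $p$.

The bounds \eqref{two} are uniform in $(U,\tau)$. Along a convergent sequence of parameters, any weak-$*$ limit of the solutions solves the limiting equation, written in the variable $\xi$. Uniqueness then gives the continuity of $U[F]$, including at $\tau=0$.

It remains to estimate $V=XF$. Constants may now depend on $\tau$. Let $\langle z\rangle=1+|z|$. Interior estimates on balls of radius $\langle z\rangle^{-1}$ give
\begin{equation}\label{interior}
|\nabla F|\lesssim\langle z\rangle W,\qquad |\nabla^2F|\lesssim\langle z\rangle^2W,
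\end{equation}
where the second bound holds in $L^5$ mean on these balls. In particular $V\to0$ at infinity. We apply $X$ to \eqref{reseq}, using $\cL^*=\Delta+4X+8$ and $X\Delta=\Delta X-\Delta$. This gives
\[
(P-4a)V=|p|XG-2|p|(F-G)+8aF=O\big((1+|p|)W\big).
\]
Hence $V\in W^{2,5}_{loc}$. For large $|p|$, the operator $P-4a$ has a positive zeroth order coefficient, and $(P-4a)W_5\ge\frac14|p|W_5$. The maximum principle outside a large ball gives $|V|\lesssim W$. So $F\in\cN$, and \eqref{interior} holds for $V$ as well.

Consequently $u$ and $y$ are bounded above and are $O(\log(2+|z|))$. Their gradients are $O(\langle z\rangle)$, and their second derivatives are $O(\langle z\rangle^2)$ in the mean. Since $F\lesssim\langle z\rangle^{-10}$, the function $F$ is regular.
\end{proof}

\begin{proof}[Proof of Lemma \ref{avg}]
By the $L^2$ bound, it suffices to treat $\theta(t)(f_k-f)$ with $\theta\in C_c^\infty(I)$. We call this function $f_k$ again and extend it periodically in $t$. Then $f_k\rightharpoonup0$, and the sequences in the hypothesis tend to zero in $W^{-1,5/4}$ of a four-dimensional torus.

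For a nonzero frequency with direction $\nu=(\nu_0,\nu')\in\mathbb S^3$, put $s=\nu_0+\omega\cdot\nu'$. The set of $p\in\operatorname{supp}\varphi$ with $|s|\le\epsilon$ has measure $O(\epsilon)$, uniformly in $\nu$. Approximating $s/(s^2+\epsilon')$ uniformly on $[-2,2]$, with $\epsilon'$ small, we find for any $\epsilon>0$ a polynomial $\Pi$ with
\[
\sup_\nu\big|(1-s\Pi(s))\varphi\big|_2\le\epsilon .
\]
Write $\Pi(s)\varphi=\sum_ia_i(\nu)\varphi_i(p)$. This is a finite sum, with polynomials $a_i$ and with $\varphi_i\in C_c^\infty(\R^3\setminus\{0\})$. The Fourier coefficients $\tilde f_k$ of $f_k$ in $(t,x)$ satisfy
\[
\int\tilde f_k\varphi\,dp=\int\tilde f_k\,(1-s\Pi(s))\varphi\,dp+\sum_ia_i(\nu)\int s\tilde f_k\varphi_i\,dp .
\]
By Plancherel's theorem, the first term defines a function whose $L^2$ norm is $O(\epsilon)$. By the hypothesis and Mikhlin's multiplier theorem, the second defines a function that tends to zero in $L^{5/4}$. The zero mode tends to zero by weak convergence. Since $\epsilon$ is arbitrary, the lemma follows.
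\end{proof}

\begin{thebibliography}{99}
\bibitem{AV1} R. Alexandre and C. Villani, \emph{On the Boltzmann equation for long-range interactions}, Comm. Pure Appl. Math. \textbf{55} (2002), 30--70.
\bibitem{AV2} R. Alexandre and C. Villani, \emph{On the Landau approximation in plasma physics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 61--95.
\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.
\bibitem{BB} S. T. Belyaev and G. I. Budker, \emph{The relativistic kinetic equation}, Soviet Phys. Dokl. \textbf{1} (1956), 218--222.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. \textbf{130} (1989), 321--366.
\bibitem{DE} M. Dudy\'nski and M. L. Ekiel-Je\.zewska, \emph{Global existence proof for relativistic Boltzmann equation}, J. Stat. Phys. \textbf{66} (1992), 991--1001.
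\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{GS} R. T. Glassey and W. A. Strauss, \emph{Asymptotic stability of the relativistic Maxwellian}, Publ. Res. Inst. Math. Sci. \textbf{29} (1993), 301--347.
\bibitem{GH} W. Golding and C. Henderson, \emph{Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation}, arXiv:2608.31071.
\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.
\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.
\bibitem{GuS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math. \textbf{234} (2025), 315--375.
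\bibitem{Ha} A. Harten, \emph{On the symmetric form of systems of conservation laws with entropy}, J. Comput. Phys. \textbf{49} (1983), 151--164.
\bibitem{HSTT1} C. Henderson, S. Snelson, A. Tarfulea and M. Taskovi\'c, \emph{Global regularity and decay estimates for the relativistic Landau equation}, arXiv:2505.12017.
\bibitem{HSTT2} C. Henderson, S. Snelson, A. Tarfulea and M. Taskovi\'c, \emph{Vacuum-filling and regularity up to the light cone for the relativistic Landau equation}, arXiv:2612.35797.
\bibitem{ISV} C. Imbert, L. Silvestre and C. Villani, \emph{On the monotonicity of the Fisher information for the Boltzmann equation}, arXiv:2409.01183.
\bibitem{JS} J. W. Jang and R. M. Strain, \emph{Asymptotic stability of the relativistic Boltzmann equation without angular cut-off}, Ann. PDE \textbf{8} (2022); arXiv:2103.15885.
\bibitem{KS} P. Kustaanheimo and E. Stiefel, \emph{Perturbation theory of Kepler motion based on spinor regularization}, J. Reine Angew. Math. \textbf{218} (1965), 204--219.
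\bibitem{LNST} H. Lee, E. Nungesser, J. Stalker and P. Tod, \emph{The massless Boltzmann equation in Minkowski spacetime}, arXiv:2606.30437.
\bibitem{Li} P.-L. Lions, \emph{On Boltzmann and Landau equations}, Philos. Trans. Roy. Soc. London Ser. A \textbf{346} (1994), 191--204.
\bibitem{Mu} A. H. Mueller, \emph{The Boltzmann equation for gluons at early times after a heavy ion collision}, Phys. Lett. B \textbf{475} (2000), 220--224.
\bibitem{PS} B. Perthame and P. E. Souganidis, \emph{A limiting case for velocity averaging}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 591--598.
\bibitem{Sa} P. Sampaio, \emph{Global solutions to the Landau--Fermi--Dirac equation}, preprint, 2024.
\bibitem{SG} R. M. Strain and Y. Guo, \emph{Stability of the relativistic Maxwellian in a collisional plasma}, Comm. Math. Phys. \textbf{251} (2004), 263--320.
\bibitem{ST} R. M. Strain and M. Taskovi\'c, \emph{Entropy dissipation estimates for the relativistic Landau equation, and applications}, J. Funct. Anal. \textbf{277} (2019), 1139--1201.
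\bibitem{STV} R. M. Strain, M. Taylor and R. Velozo Ruiz, \emph{Future global stability of Maxwell--J\"uttner equilibria and vacuum for the massless Boltzmann equation on FLRW spacetimes}, arXiv:2606.00175.
\bibitem{V96} C. Villani, \emph{On the Cauchy problem for Landau equation: sequential stability, global existence}, Adv. Differential Equations \textbf{1} (1996), 793--816.
\bibitem{V98} C. Villani, \emph{On the spatially homogeneous Landau equation for Maxwellian molecules}, Math. Models Methods Appl. Sci. \textbf{8} (1998), 957--983.
\end{thebibliography}
\end{document}
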